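\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{rmk}[theo]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\V}{\mathcal V}
\newcommand{\OO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Def}{Def}
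\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}

\title{On the universality of the deformation theory of vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that deformations of vertex operator algebras obey Murphy's law. The formal neighbourhood of any complex point of any scheme of finite type over $\Q$ is the universal deformation space of a simple, self-dual, strongly finitely generated vertex operator algebra, which can be taken unitary when the point is real. Up to smooth factors, no other singularities occur. The universal families are algebraic, so every variety over $\Q$ is birationally a moduli space of such algebras. As an application, we prove that the central charges of the rigid ones are exactly the algebraic numbers.
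\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $V$ be a vertex operator algebra over $\C$. A \emph{deformation} of $V$ over a local Artinian $\C$-algebra $A$ with residue field $\C$ is a graded vertex algebra over $A$ with free weight spaces, together with an identification of its special fibre with $V$. Isomorphism classes of deformations form a functor $\Def_V$, and $V$ is \emph{rigid} if all its deformations over $\C[\hbar]/\hbar^2$ are trivial. We say that $V$ is \emph{of finite type} if it is of CFT type, self-dual and strongly finitely generated.

Butson and Nair \cite{BN} develop an order-by-order obstruction theory for deformations and quantizations of vertex algebras, and use it to prove the rigidity of the boundary Virasoro minimal models. Such a theory describes each step in the construction of a deformation, but it leaves open what the resulting moduli spaces look like. In the familiar examples they are points, or are parameterized by the levels and structure constants of a Lie algebra. Our main result is that every scheme over $\Q$ occurs, even for simple and unitary algebras:

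\begin{theo}\label{thm:main}
Let $Z$ be a scheme of finite type over $\Q$ and let $z\in Z(\C)$. There are an affine open neighbourhood $Z^\circ\subset Z_\C$ of $z$, a flat family $\V$ of vertex operator algebras over $Z^\circ$, and a subset $Z^*\subset Z^\circ(\C)$ containing $z$, whose complement is a countable union of nowhere dense Zariski closed subsets, with the following properties.
\begin{enumerate}[(i)]
\item The fibres $\V_y$, $y\in Z^*$, are simple, of finite type, and pairwise non-isomorphic.
\item The family is universal at every $y\in Z^*$, that is, it induces an isomorphism of functors
\[ \Spf\widehat\OO_{Z_\C,y}\xrightarrow{\ \cong\ }\Def_{\V_y}. \]
\item If $z$ is real, then $\V_y$ is unitary for all real $y$ sufficiently close to $z$, including $y=z$.
\end{enumerate}
\end{theo}

Thus the moduli space of a unitary vertex operator algebra can be non-reduced, and the first non-vanishing obstruction can appear at any prescribed order. There are also maximal families of such algebras parameterized by curves of any genus, or by varieties of general type. The restriction to schemes over $\Q$ is necessary, so that Theorem \ref{thm:main} gives the complete list of singularities up to smooth factors:

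\begin{theo}\label{thm:converse}
Let $V$ be a simple vertex operator algebra of finite type. There are a scheme $Z$ of finite type over $\Q$, a point $z\in Z(\C)$, and a formally smooth morphism $\Spf\widehat\OO_{Z_\C,z}\to\Def_V$.
\end{theo}

Our last result concerns isolated points. The rigidity theorem of \cite{BN} is motivated by the folklore that rational conformal field theories are isolated. Strongly rational vertex operator algebras have rational central charge \cite{AM,DLM}, and one may ask how much of this arithmetic is forced by rigidity alone. The answer is that only algebraicity is forced:

\begin{theo}\label{thm:c}
A complex number is the central charge of a rigid, simple vertex operator algebra of finite type if and only if it is algebraic.
\end{theo}

Irrational values occur for unitary algebras as well. In Section \ref{ssec:ico} the six diagonals of the icosahedron give a rigid unitary example of central charge $(93+45\sqrt5)/2$.

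The construction is as follows. Take $n$ parafermion algebras of $\slt$, at levels $k_1,\dots,k_n$, and dress the $i$th parafermion with a vertex operator of charge $b_i$ for a system of $r$ free bosons. The dressed fields are mutually local when the Gram matrix of the $b_i$ has the form
\[ N+\diag(2/k_1,\dots,2/k_n) \]
with $N$ an even integral matrix. For $r<n$ this is a determinantal condition on the levels. We prove that the resulting algebra has no deformations other than those obtained by moving the levels within this determinantal scheme, and that such schemes are universal.

\subsection{Relation to previous work}

Deformation complexes for chiral and vertex algebras are due to Tamarkin \cite{Ta}, Huang \cite{Hu}, and Bakalov--De Sole--Heluani--Kac \cite{BDHK}. Kovalchuk--Qi \cite{KQ} determine the first order deformations of freely generated algebras, and rigidity theorems are proved in \cite{LQ,BN}. As in \cite{Hu,KQ,LQ}, our deformations preserve the grading by conformal weight. The theory of \cite{BN} also allows deformations that do not, and these are not considered here. Our results say nothing about the conjectured rigidity of rational algebras.

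Theorem \ref{thm:main} is modelled on Mn\"ev's universality theorem \cite{Mn} and Vakil's Murphy's law \cite{Va}, though neither is used in the proof. Isolated irrational central charges were found long ago as solutions of Jacobi identities in the $\mathcal W$-algebra bootstrap \cite{BFK,KW}. Virasoro vectors of irrational algebraic central charge also arise from the Virasoro master equation \cite{HKOC}.

Several of our ingredients are known. Exchanging one Heisenberg subalgebra for another is an instance of the theory of vacuum spaces and generalized vertex algebras \cite{DL,Li01,Mo}. Its prototype is the correspondence between affine $\slt$ and the $N=2$ algebra \cite{KS,FST}. We need it over arbitrary base rings, and so include proofs. The positivity statement behind Section \ref{ssec:unitary} goes back to Dixon--Peskin--Lykken \cite{DPL}. The decoupling relations of Section \ref{ssec:fg} are of the kind found in \cite{dBFH,DLY}, and the induction there is an argument of Miyamoto \cite{Mi}. Finally, Tun\c{c}el--Vavasis--Xu \cite{TVX} prove that completing the diagonal of a symmetric matrix to a positive semidefinite matrix of low rank is complete for the existential theory of the reals. Proposition \ref{prop:matrix} is a scheme-theoretic counterpart of their result, and it uses a similar Schur complement device.

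\subsection{Outline}

Section \ref{sec:prelim} fixes conventions. In Section \ref{sec:charged} we construct the operation that exchanges Heisenberg subalgebras. In Section \ref{sec:det} we use it to define a family of vertex operator algebras over a determinantal scheme, and we establish simplicity, finite generation and unitarity. In Section \ref{sec:def} we show that this family is universal, and we prove Theorem \ref{thm:converse}. In Section \ref{sec:univ} we treat the determinantal schemes and deduce Theorem \ref{thm:main}. Section \ref{sec:ex} contains examples and the proof of Theorem \ref{thm:c}.

\section{Vertex algebraic preliminaries}\label{sec:prelim}

Rings are commutative $\Q$-algebras. Vertex algebras are $\Z$-graded by weight, $W=\bigoplus_w W_w$, and homomorphisms preserve weights. A vertex algebra $W$ over $R$ is \emph{of CFT type} if $W_w=0$ for $w<0$, $W_0=R\one$, and each $W_w$ is finitely generated and projective. In this case $W_1$ is a Lie algebra under $[a,b]=a_{(0)}b$, with an invariant symmetric form given by $a_{(1)}b=(a,b)\one$. The modes $a_m=a_{(m)}$ satisfy the corresponding affine relations.

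A \emph{vertex operator algebra} is a vertex algebra $V$ of CFT type with a conformal vector $\omega$ inducing the grading. Over $\C$, we call $V$ \emph{self-dual} if $L_1V_1=0$. It then has a unique invariant bilinear form with $\langle\one,\one\rangle=1$, which is non-degenerate if $V$ is simple \cite{Li94}. For $u,v\in V_w$, invariance gives
\begin{equation}\label{eq:form}
\langle u,v\rangle\one=(-1)^w\sum_{j\ge0}\frac1{j!}(L_1^ju)_{(2w-1-j)}v.
\end{equation}
Following \cite{DLin}, $V$ is \emph{unitary} if it has a conjugate-linear involutive automorphism $\theta$, fixing $\omega$, such that $(u|v)=\langle\theta u,v\rangle$ is positive definite. For any such $\theta$, positive or not, the adjoint of $a_m$ for $a\in V_1$ is $-(\theta a)_{-m}$.

Let $C_1(V)$ be the span of the products $u_{(-j)}v$ of homogeneous vectors for which either $j\ge2$, or $j=1$ and $u,v$ have positive weight. By induction on the weight, a graded complement to $C_1(V)$ strongly generates $V$.

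We write $V^k(\slt)$ for the universal affine vertex algebra, with $(e,f)=k$ and $(h,h)=2k$. We use the following two results.
\begin{enumerate}[(a)]
\item $V^k(\slt)$ is simple if $k+2\in\C\setminus\Q_{\ge0}$ \cite{GK}.
\item The vertex operator algebra of a positive definite even lattice is unitary, with $\theta$ acting by $-1$ on the currents given by lattice vectors \cite{DLin}.
\end{enumerate}

\section{Algebras of the charged kind}\label{sec:charged}

Fix a ring $R$, and let $\Lambda=\Z^n$ with standard basis $\alpha_1,\dots,\alpha_n$.

\subsection{Vacuum spaces}

\begin{defn}
A \emph{charge space} is a finitely generated projective $R$-module $\fa$ with a perfect symmetric bilinear form and a homomorphism $\Lambda\to\fa$, $\lambda\mapsto a_\lambda$. We write $a_i=a_{\alpha_i}$.

An \emph{$\fa$-charged vertex algebra} is a $\Lambda$-graded vertex algebra $W=\bigoplus_\lambda W^\lambda$ over $R$, with a linear map $\fa\to W^0_1$, such that
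\begin{enumerate}[(i)]
\item $[J_m,J'_l]=m(J,J')\delta_{m+l,0}$ for $J,J'\in\fa$, and $J_0$ acts on $W^\lambda$ by $(J,a_\lambda)$;
\item for each $\lambda$, the modules $W^\lambda_w$ are finitely generated and projective, and vanish for $w\ll0$.
\end{enumerate}
\end{defn}

Let $\Omega=\Omega(W)$ be the common kernel of the $J_m$ with $m>0$, and let $\fa_-$ be the span of the $J_m$ with $m<0$. Locally on $\Spec R$, the non-zero modes generate a Weyl algebra whose derivatives act locally nilpotently. Since $\Q\subset R$, Taylor's formula gives
\[ W=\Sym(\fa_-)\otimes_R\Omega, \]
and likewise for every submodule stable under these modes. Let $\pr:W\to\Omega$ be the projection with kernel $\fa_-W$, and put
\[ Y_\Omega(u,z)v=\pr Y(u,z)v\qquad\text{for } u,v\in\Omega. \]
All of this commutes with base change.

\begin{lemma}\label{lem:vacuum}
Let $W$ and $W'$ be $\fa$-charged vertex algebras.
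\begin{enumerate}[(i)]
\item A linear isomorphism $\Omega(W)\to\Omega(W')$ preserving both gradings, $\one$ and $Y_\Omega$ extends uniquely to an isomorphism of $\fa$-charged vertex algebras.
\item The $\Lambda$-graded subalgebras of $W$ containing $\fa$ are the $\Sym(\fa_-)\otimes\Omega'$ with $\Omega'\subset\Omega$ a $\Lambda$-graded submodule containing $\one$ and closed under $Y_\Omega$. In the same way, $\Lambda$-graded left ideals correspond to $\Lambda$-graded submodules stable under all $Y_\Omega(u,z)$.
\item Let $u\in\Omega^\lambda$ and $v\in\Omega^\mu$, and let $s,s'\in\Sym(\fa_-)$ have weights $d,d'$. Then $\pr Y(su,z)s'v$ is an $R$-multiple of $z^{-d-d'}Y_\Omega(u,z)v$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $u\in\Omega^\lambda$ and $m\in\Z$, the commutator formula reads
\begin{equation}\label{eq:comm}
[J_m,Y(u,z)]=(J,a_\lambda)z^mY(u,z).
\end{equation}
Put $E(z)=\exp\big(\sum_{m>0}(a_\lambda)_{-m}z^m/m\big)$. For $v\in\Omega$, the series $E(z)^{-1}Y(u,z)v$ is killed by all positive modes, so it equals its own projection. Hence $Y(u,z)v=E(z)Y_\Omega(u,z)v$. Equation \eqref{eq:comm} with $m<0$ now determines $Y(u,z)$ on all of $W$, and the fields $Y(su,z)$ are normally ordered products of $Y(u,z)$ with derivatives of currents. Thus $Y$ is given by universal formulas in $Y_\Omega$ and the Heisenberg modes, which proves (i) and (ii).

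For (iii), expand the normally ordered product. The creation modes are killed by $\pr$, and the other modes preserve $\Sym(\fa_-)v$. This reduces us to $s=1$, and then \eqref{eq:comm} reduces us to $s'=1$. Each step trades Heisenberg weight for an equal power of $z^{-1}$.
\end{proof}

\subsection{Changing the charges}

Let $\fa$ and $\fb$ be charge spaces such that
\[ (b_\lambda,b_\mu)-(a_\lambda,a_\mu)=N(\lambda,\mu) \]
for a non-degenerate even integral form $N$ on $\Lambda$. Fix a bimultiplicative $\varepsilon:\Lambda\times\Lambda\to\{\pm1\}$ with $\varepsilon(\lambda,\lambda)=(-1)^{N(\lambda,\lambda)/2}$. We use the same $\varepsilon$ for $N$ and for $-N$.

\begin{prop}\label{prop:twist}
There is a functor $T=T_{\fa\to\fb}$ from $\fa$-charged to $\fb$-charged vertex algebras, commuting with base change, such that $\Omega(TW)^\lambda=\Omega(W)^\lambda$ with weights raised by $N(\lambda,\lambda)/2$, and
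\begin{equation}\label{eq:twist}
Y^{TW}_\Omega(u,z)v=\varepsilon(\lambda,\mu)z^{N(\lambda,\mu)}Y^W_\Omega(u,z)v\qquad\text{for } u\in\Omega^\lambda,\ v\in\Omega^\mu.
\end{equation}
The identity of $\Omega$ extends to an isomorphism $T_{\fb\to\fa}T_{\fa\to\fb}W\cong W$.
\end{prop}

\begin{proof}
Let $\bar\fa$ be $\fa$ with its form negated, and let $\fc=\bar\fa\oplus\fb$ with $c_\lambda=(a_\lambda,b_\lambda)$. Then $(c_\lambda,c_\mu)=N(\lambda,\mu)$, so $\fc$ is an orthogonal sum $(\Lambda\otimes R)\oplus\fc'$. Let $F$ be the tensor product of the lattice vertex algebra of $(\Lambda,N)$ with the Heisenberg vertex algebra of $\fc'$. It is $\fc$-charged. Its vacuum space has a basis of vectors $|\lambda\rangle$ of weight $N(\lambda,\lambda)/2$, with
\[ Y_\Omega(|\lambda\rangle,z)|\mu\rangle=\varepsilon(\lambda,\mu)z^{N(\lambda,\mu)}|\lambda+\mu\rangle. \]
The subalgebra $P=\bigoplus_\lambda W^\lambda\otimes F^\lambda$ of $W\otimes F$ is charged for $\fa\oplus\bar\fa\oplus\fb$. Identify $\Omega(P)$ with $\Omega=\Omega(W)$ by $u\mapsto u\otimes|\lambda\rangle$. Then $Y^P_\Omega$ is the right hand side of \eqref{eq:twist}.

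The diagonal $\fd\subset\fa\oplus\bar\fa$ is isotropic, and its zero modes vanish on $P$. Its commutant is therefore
\[ P^\fd=\Sym(\fd_-)\otimes\Sym(\fb_-)\otimes\Omega, \]
and $\fd$ is central in $P^\fd$. Define $TW=P^\fd/\fd_-P^\fd$. This is a $\fb$-charged vertex algebra with vacuum space $\Omega$. It satisfies \eqref{eq:twist} because $\pr:P^\fd\to\Omega$ factors through it. The last assertion follows from \eqref{eq:twist} and Lemma \ref{lem:vacuum}(i).
\end{proof}

We keep the notation $F$, $P$ and $\fd$ below, and we represent elements of $TW$ by elements of the subspace $\Sym(\fb_-)\otimes\Omega\subset P^\fd$.

\section{Algebras of the determinantal kind}\label{sec:det}

\subsection{The family}

A matrix over $R$ \emph{has rank $r$} if its minors of size $r+1$ vanish and its minors of size $r$ generate the unit ideal. If a symmetric $n\times n$ matrix $G$ has rank $r$, then $R^n/\ker G$ is projective of rank $r$, its formation commutes with base change, and $G$ induces a perfect form on it. Conversely, the Gram matrix of $n$ generators of such a module has rank $r$.

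Fix a positive definite even integral matrix $N$ of size $n$, and put $G(x)=N+\diag(x_1,\dots,x_n)$. Let $\M=\M(N,r)\subset\A^n_\Q$ be the locally closed subscheme with
\[ \M(R)=\{x\in R^n : G(x)\text{ has rank } r,\text{ and all } x_i \text{ and } 1+x_i\text{ are units}\}. \]
A point $x\in\M(\C)$ is \emph{irrational} if no $x_i$ lies in $\Q$.

For $x\in\M(R)$, let $\fa_x$ be $R^n$ with the form $\diag(x)$, and let $\fb_x$ be $R^n/\ker G(x)$ with the form $G(x)$. Both are charge spaces under the evident maps from $\Lambda$. Put $k_i=2/x_i$ and
\[ U_x=\bigotimes_{i=1}^nV^{k_i}(\slt). \]
This is $\fa_x$-charged, with $a_i\mapsto h_i/k_i$ and with $e_i$, $f_i$ in degrees $\alpha_i$, $-\alpha_i$.

\begin{defn}
For $x\in\M(R)$, define $V_x=T_{\fa_x\to\fb_x}U_x$.
\end{defn}

\begin{prop}\label{prop:basic}
The vertex algebra $V=V_x$ has the following properties.
\begin{enumerate}[(i)]
\item The lowest weight space of $V^\lambda$ has rank one, and its weight is
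\[ \Delta(\lambda)=|\lambda|+\tfrac12N(\lambda,\lambda),\qquad\text{where } |\lambda|=\textstyle\sum_i|\lambda_i|. \]
Moreover, $V$ is of CFT type and $V_1=\fb_x$.
\item $V$ is generated by $\fb_x$ and the lowest weight vectors $\psi_i^\pm\in V^{\pm\alpha_i}$ corresponding to $e_i,f_i$. They satisfy $(\psi_i^+)_{(2\Delta(\alpha_i)-1)}\psi_i^-=\pm k_i\one$.
\item $V$ is a vertex operator algebra with $L_1V_1=0$, of central charge
\begin{equation}\label{eq:c}
c=r-n+\sum_{i=1}^n\frac3{1+x_i}.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
By the PBW theorem, the lowest weight space of $U_x^\lambda$ has weight $|\lambda|$ and rank one, and $\Omega^0_1=0$. Since $\Delta(\lambda)\ge2$ for $\lambda\ne0$, this gives (i). Part (ii) follows from Lemma \ref{lem:vacuum}(ii) and \eqref{eq:twist}.

For (iii), write the Sugawara vector of $U_x$ as $\omega_K+\omega_\fa$, where $\omega_\fa$ is the standard conformal vector of the Heisenberg subalgebra and $\omega_K$ commutes with that subalgebra. The conformal vector of $P$ is then a sum $\omega+\omega'$ of commuting Virasoro vectors, where
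\[ \omega=\omega_K+\omega_\fb\in P^\fd,\qquad \omega'=\omega_\fa+\omega_{\bar\fa}=\sum_iD^i_{-1}\tilde D^i_{-1}\one. \]
Here $D^i$ and $\tilde D^i$ are dual bases of the diagonal and the antidiagonal of $\fa_x\oplus\bar\fa_x$. For $v\in\Sym(\fb_-)\otimes\Omega$ we have $L'_mv=0$ for $m\ge0$, and $L'_{-1}v\in\fd_-P^\fd$. Hence $\omega$ induces the grading and the translation operator of $V$, and $L_1V_1=0$. Its central charge is $\sum_i3k_i/(k_i+2)-n+r$, which is \eqref{eq:c}.
\end{proof}

\begin{prop}\label{prop:simple}
Let $x\in\M(\C)$ be irrational. Then $\lambda\mapsto b_\lambda$ is injective and $V_x$ is simple. If the $N_{ii}$ are distinct, $x'$ is irrational, and $V_x\cong V_{x'}$, then $x=x'$.
\end{prop}

\begin{proof}
If $b_\lambda=0$ then $G(x)\lambda=0$, so $x_i\lambda_i\in\Z$ for all $i$, and so $\lambda=0$. The $V_x^\lambda$ are therefore the joint eigenspaces of the zero modes of $\fb_x$, and every ideal is $\Lambda$-graded. The algebra $U_x$ is simple by (a), and its left ideals are ideals because it is conformal. Hence $V_x$ is simple, by Lemma \ref{lem:vacuum}(ii) and \eqref{eq:twist}.

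An isomorphism $V_x\cong V_{x'}$ restricts to an isometry $\fb_x\cong\fb_{x'}$ that sends $b_\lambda$ to $b_{g\lambda}$, for some $g\in GL(\Lambda)$ preserving $\Delta$. Applying this to all multiples of $\lambda$ shows that $g$ preserves $|\lambda|$ and $N(\lambda,\lambda)$ separately. Thus $g\alpha_i=\pm\alpha_j$ with $N_{jj}=N_{ii}$, which forces $j=i$. Since $(b_i,b_i)=N_{ii}+x_i$, we get $x=x'$.
\end{proof}

\subsection{Finite generation}\label{ssec:fg}

Let $E=V^k(\slt)$, and let $E^m$ be the eigenspace of $h_0$ with eigenvalue $2m$. Put $C^0=C_1(E^0)$. For $m\neq0$, let $C^m$ be the span of the $u_{(-1)}v$ with $u\in E^0$ of positive weight and $v\in E^m$. Replacing $u$ by its derivatives shows that $C^m$ contains $u_{(-j)}v$ for all $j\ge1$.

\begin{lemma}\label{lem:cofinite}
If $k\notin\Q$, then $E^m/C^m$ is finite dimensional for every $m\in\Z$.
\end{lemma}

\begin{proof}
For $p,q\ge1$, the operator $X_{p,q}=(e_{-p}f_{-q}\one)_{(-1)}$ equals
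\[
e_{-p}f_{-q}+\sum_{j\ge0}\left[\binom{p+q+j-1}{p-1}\binom{-j-1}{q-1}e_{-p-q-j}f_j+\binom{p+q+j-1}{q-1}\binom{-j-1}{p-1}f_{-p-q-j}e_j\right].
\]
We work in weight $w\ge2$, and order PBW monomials with the modes of $h$ on the left. A monomial containing a mode of $h$ lies in $C^m$. Moreover, $e_{-p}f_{-q}v$ agrees with $X_{p,q}v$ up to shorter monomials. By induction on the length, $E^1_w$ is spanned modulo $C^1$ by $e_{-w}\one$, and $E^0_w$ is spanned modulo $C^0$ by the vectors $v_p=e_{-p}f_{p-w}\one$ with $0<p<w$.

Let $m=1$, and consider
\[ X_{w-2,1}\,e_{-1}\one-X_{1,1}\,e_{2-w}\one\in C^1. \]
Its terms of length three cancel. The level enters only when a positive mode is contracted with a negative one, while reordering negative modes produces integer coefficients. So this element is congruent to $(\alpha k+\beta)e_{-w}\one$, where $\beta\in\Z$ and
\[ \alpha=\binom{w-1}{2}-(w-2)=\frac{(w-2)(w-3)}2. \]
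Since $k$ is irrational, $\alpha k+\beta\ne0$ for $w\ge4$. This settles the case $m=1$.

Let $m=0$. Since $\partial E^0\subset C^0$, we have $v_p\equiv(-1)^{p-1}\binom{w-2}{p-1}v_1$. Put $w=s+4$ and consider
\[ X_{1,1}\,e_{-2}f_{-s}\one-X_{2,1}\,e_{-1}f_{-s}\one\in C^0. \]
Its terms of length four cancel. The coefficient of $k$ is congruent to
\[ (2v_4+sv_2)-\big(3v_4-s(s+1)v_1\big)\equiv\frac{s(s-1)(s+4)}6\,v_1, \]
and the remaining terms are congruent to an integer multiple of $v_1$. Hence $v_1\in C^0$ for $w\ge6$.

Now let $m\ge1$ and assume the result for $m$. Let $\xi$ be a linear functional on $E^{m+1}$ that kills $C^{m+1}$. For $a\in E^1$ and $b\in E^m$, put $\phi(a,b)=\xi(Y(a,z)b)\in\C((z))$. These series determine $\xi$, by the PBW theorem. For $u\in E^0$ of positive weight, normal ordering and the commutator formula give
\[
\phi(u_{(-1)}a,b)=\sum_{j\ge0}z^{-j-1}\phi(a,u_{(j)}b),\qquad
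\phi(a,u_{(-1)}b)=\sum_{j\ge0}(-z)^{-j-1}\phi(u_{(j)}a,b).
\]
Both identities lower the total weight. Choose finite homogeneous bases $a^p$ and $b^q$ of complements to $C^1$ and $C^m$. Every $\phi(a,b)$ is then a $\C[z^{-1}]$-linear combination of the $\phi(a^p,b^q)$, with coefficients independent of $\xi$. As $\frac{d}{dz}\phi(a,b)=\phi(\partial a,b)$, the $\phi(a^p,b^q)$ solve a fixed finite system of first order linear differential equations. The space of such $\xi$ is therefore finite dimensional. Negative $m$ follow by the Chevalley involution.
\end{proof}

\begin{prop}\label{prop:fg}
If $x\in\M(\C)$ is irrational, then $V=V_x$ is strongly finitely generated.
\end{prop}

\begin{proof}
Write $U=U_x$. Among the products $u_{(-j)}v$ spanning $C_1(U)$, take those with $u\in U^\lambda$, $v\in U^\mu$ and $N(\lambda,\mu)\ge0$, and let $C$ be their span. We first show that $C$ has finite codimension in $U$.

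Each $U^\lambda/(C\cap U^\lambda)$ is a quotient of $\bigotimes_iE^{\lambda_i}/C^{\lambda_i}$, where the $i$th factor is taken at level $k_i$. It is finite dimensional by Lemma \ref{lem:cofinite}. For $\lambda_i\ne0$, put $\mu_i=\operatorname{sign}(\lambda_i)\alpha_i$. Then $N(\lambda,\lambda)=\sum_i|\lambda_i|N(\mu_i,\lambda)$, so $N(\mu_i,\lambda)\ge N(\lambda,\lambda)/|\lambda|$ for some such $i$. For all but finitely many $\lambda$, it follows that $N(\mu_i,\lambda-\mu_i)>0$. Suppose that $\lambda_i>0$, the other case being symmetric. Every PBW monomial in $U^\lambda$ contains a mode of $e_i$, and we may order these modes first. Therefore $U^\lambda=\sum_{j\ge1}(e_i)_{-j}U^{\lambda-\alpha_i}\subset C$. This proves that $U/C$ is finite dimensional.

Next we show that $\pr C\subset\pr C_1(V)$ inside $\Omega$. Consider a product $(su)_{(-j)}(s'v)$ among those spanning $C$, in the notation of Lemma \ref{lem:vacuum}(iii). By that lemma and \eqref{eq:twist}, its projection is a multiple of the projection of the product $u_{(-j')}v$ taken in $V$, where
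\[ j'=j+d+d'+N(\lambda,\mu). \]
If $j'\ge2$, this product lies in $C_1(V)$. If $j'=1$, then $j=1$ and $d=d'=0$. In that case $u$ and $v$ have positive weight, and the product again lies in $C_1(V)$.

Thus $C_1(V)+\fb_-V$ has finite codimension in $V$. Since $\fb_-V\subset V_1+C_1(V)$, so does $C_1(V)$.
\end{proof}

\subsection{Unitarity}\label{ssec:unitary}

\begin{prop}\label{prop:unitary}
Let $x\in\M(\R)$. If $G(x)$ is positive semidefinite and $-1<x_i<0$ for all $i$, then $V_x$, taken over $\C$, is unitary.
\end{prop}

\begin{proof}
The levels satisfy $k_i<-2$. For real $k<-2$, let $\theta$ be the conjugate-linear involution of $E=V^k(\slt)$ with $\theta e=f$, $\theta f=e$ and $\theta h=-h$. Its Hermitian form satisfies $e_m^\dagger=-f_{-m}$ and $h_m^\dagger=h_{-m}$. By (a) the form is non-degenerate, so its signature on each $E_w$ is independent of $k<-2$.

Rescale all modes by $|k|^{-1/2}$ and let $k\to-\infty$. The commutation relations tend to those of three free bosons. The Gram matrix of the PBW basis tends to an invertible diagonal matrix, in which the sign of a monomial is $-1$ raised to its number of modes of $h$. The generating series of the signatures is therefore
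\[ \prod_{j\ge1}(1+q^j)^{-1}(1-q^j)^{-2}. \]
Now $E$ is the tensor product, as a Hermitian space, of $\Omega(E)$ with the Fock space of $h$, and the latter has signature series $\prod_j(1+q^j)^{-1}$. The signature series of $\Omega(E)$ thus equals its character, so $\Omega(E)$ is positive definite. Hence so is $\Omega(U_x)$.

Define $\theta$ on $F$ by (b) on the lattice factor, and by minus complex conjugation on $\fc'$. The resulting involution of $U_x\otimes F$ preserves $P$ and $\fd$, so it descends to $V_x$. By the proof of Proposition \ref{prop:basic}, the operators $L_1$ of $P$ and of $V_x$ agree on $\Sym(\fb_-)\otimes\Omega$. By \eqref{eq:form}, so do the Hermitian forms. Thus $V_x$ is the orthogonal sum of the Hermitian spaces
\[ \Sym(\fb_-)\otimes\Omega(U_x)^\lambda\otimes\C|\lambda\rangle. \]
All three factors are positive definite, the first because $G(x)$ is positive semidefinite.
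\end{proof}

\section{Deformation theory}\label{sec:def}

\subsection{Universality of the family}

\begin{theo}\label{thm:def}
Let $x\in\M(\C)$ be irrational. Then $y\mapsto V_y$ defines an isomorphism
\[ \Spf\widehat\OO_{\M_\C,x}\xrightarrow{\ \cong\ }\Def_{V_x}. \]
\end{theo}

\begin{proof}
Let $W$ be a deformation of $V=V_x$ over $(A,\mathfrak m)$. We show that $W$ is charged, and then undo the change of charges.

\emph{Step 1: the $\Lambda$-grading lifts.} Put $\fg=W_1$. Since $V_1$ is abelian, $[\fg,\fg]\subset\mathfrak m\fg$, so $\fg$ is a finite dimensional nilpotent Lie algebra over $\C$. It acts by zero modes on each $W_w$, which therefore splits into generalized weight spaces. Filtering by powers of $\mathfrak m$ shows that the weights are the functionals $J\mapsto(J\bmod\mathfrak m,\,b_\lambda)$. These are distinct for distinct $\lambda$, by Proposition \ref{prop:simple}. Zero modes are $A$-linear derivations, so we obtain a grading $W=\bigoplus_\lambda W^\lambda$ of vertex algebras over $A$. Each $W^\lambda_w$ is a direct summand of $W_w$, hence free, and it lifts $V^\lambda_w$.

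\emph{Step 2: $\fg$ is abelian.} Lift $\psi_i^\pm$ to a generator of the lowest weight space of $W^{\pm\alpha_i}$. This space is free of rank one, so
\[ J_0\psi_i^\pm=\beta_i^\pm(J)\psi_i^\pm \]
for $A$-linear maps $\beta_i^\pm:\fg\to A$ that vanish on $[\fg,\fg]$. Modulo $\mathfrak m$ we have $\beta_i^+=(\,\cdot\,,b_i)$, and the $b_i$ span $\fb_x$. By Nakayama's lemma, the $\beta_i^+$ generate the dual of the free module $\fg$. Hence $[\fg,\fg]=0$.

\emph{Step 3: $W$ is charged.} The form on $\fg$ is perfect, so $\beta_i^+=(\,\cdot\,,g_i)$ for elements $g_i$ that generate $\fg$. Put $g_\lambda=\sum_i\lambda_ig_i$. By Proposition \ref{prop:basic}(ii), some product of $\psi_i^+$ and $\psi_i^-$ is a unit multiple of $\one$. Applying $J_0$ to it gives $\beta_i^-=-\beta_i^+$. By the same proposition and Nakayama's lemma, $\fg$ and the $\psi_i^\pm$ generate $W$. The operator acting by $J_0-(J,g_\lambda)$ on $W^\lambda$ is a derivation that kills these generators, so it vanishes. Thus $W$ is $\fg$-charged.

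Let $\Gamma$ be the Gram matrix of the $g_i$. It has rank $r$, it lifts $G(x)$, and it depends only on the isomorphism class of the deformation $W$. For $W=V_y$ it equals $G(y)$. This proves that $y\mapsto V_y$ is injective.

\emph{Step 4: recovering the currents.} Let $\fa$ be $A^n$ with the form $\Gamma-N$, which is perfect because it lifts $\diag(x)$. Put $U=T_{\fg\to\fa}W$. By Proposition \ref{prop:twist}, $U$ is an $\fa$-charged deformation of $U_x$. In particular it is of CFT type, and
\[ U_1=\fa\oplus\bigoplus_i(Ae_i\oplus Af_i) \]
for lifts $e_i$ and $f_i$ of degrees $\alpha_i$ and $-\alpha_i$. For $J\in\fa$, invariance gives $(J,[e_i,f_i])=(J,a_i)(e_i,f_i)$. Therefore
\[ [e_i,f_i]=(e_i,f_i)\,a_i, \]
where $(e_i,f_i)$ is a unit. For $i\ne j$, both $e_i$ and $f_i$ commute with $e_j$ and $f_j$, because $U_1$ has no component of degree $\pm\alpha_i\pm\alpha_j$. The Jacobi identity then gives $(a_i,a_j)e_j=[a_i,e_j]=0$. Hence $\Gamma-N$ is diagonal. That is, $\Gamma=G(y)$ for a point $y\in\M(A)$ lifting $x$, and we have $\fa=\fa_y$ and $\fg=\fb_y$.

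Rescale $f_i$ by an element of $1+\mathfrak m$ so that $(e_i,f_i)=2/y_i$, and put $h_i=2a_i/y_i$. The triples $e_i,h_i,f_i$ now satisfy the relations of commuting affine $\slt$ algebras at levels $2/y_i$. We obtain a homomorphism $U_y\to U$ of $\fa_y$-charged vertex algebras. It is the identity modulo $\mathfrak m$, so it is an isomorphism. Applying $T_{\fa_y\to\fb_y}$ gives an isomorphism of deformations $V_y\cong W$.
\end{proof}

The tangent space at $G$ to the scheme of symmetric matrices of rank $r$ consists of the symmetric forms that vanish on $\ker G$. Hence:

\begin{coro}\label{cor:tangent}
For irrational $x$, the first order deformations of $V_x$ correspond to the diagonal quadratic forms on $\C^n$ that vanish on $\ker G(x)$.
\end{coro}

\subsection{Proof of Theorem \ref{thm:converse}}

Choose linearly independent strong generators $u^1,\dots,u^p$ of $V$, homogeneous of positive weight. A \emph{word} is an expression $u^{i_1}_{(n_1)}\cdots u^{i_s}_{(n_s)}\one$, and its \emph{degree} is the sum of the weights of $u^{i_1},\dots,u^{i_s}$. Choose a basis $B$ of $V$ that consists of words with all $n_j<0$ and contains $\one$ and the $u^i=u^i_{(-1)}\one$.

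Consider the graded vertex algebra structures on the free $R$-module with basis $B$ in which each element of $B$ is the value of its own word. Each instance of the axioms is a polynomial equation over $\Q$ in finitely many structure constants. So this functor of $R$ is represented by a $\Q$-algebra $S$, and $V$ defines a complex point $z$ of $\Spec S$. The Artinian points of $\Spec S$ centred at $z$ map to $\Def_V$. This map is formally smooth: generators lift along any surjection of Artinian rings, and the words in $B$ then form a basis by Nakayama's lemma.

Let $S_0\subset S$ be the subalgebra generated by the finitely many non-zero coordinates of the products $u^i_{(j)}u^l$ with $j\ge0$. We claim that every word of weight zero has its value in $S_0\one$. A non-empty word of weight zero contains a non-negative mode, which we commute to the right until it kills $\one$. Each commutator is an $S_0$-linear combination of modes of basis words whose degree is less than the sum of the weights of the two generators involved. Expanding these modes produces finitely many words of smaller degree, with integer coefficients. The claim follows by induction on the degree.

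Since $V$ is simple, for each $w$ there are products $\xi_1,\dots,\xi_d$ of modes of the generators that map $V_w$ to $V_0=\C$ and form a basis of $V_w^*$. By the claim, the matrix $(\xi_ab)$, for $b\in B$ of weight $w$, has entries in $S_0$. Its determinant $\delta_w$ does not vanish at $z$. By the claim and Cramer's rule, every word of weight $w$ has its coordinates in $S_0[\delta_w^{-1}]$. Every structure constant is an integral combination of such coordinates. Thus $S_0\subset S$ becomes an equality after inverting all the $\delta_w$, and we may take $Z=\Spec S_0$. \hfill$\Box$

\section{Universality of the determinantal schemes}\label{sec:univ}

\subsection{The main result on matrices}

Let $H$ be a symmetric rational $n\times n$ matrix with zero diagonal. Let $\D(H,r)\subset\A^n_\Q$ be the scheme of those $d$ for which $H+\diag(d)$ has rank $r$.

\begin{prop}\label{prop:matrix}
Let $Z$ be an affine scheme of finite type over $\Q$, let $z\in Z(\C)$, and let $\tau\in\OO(Z)$ satisfy $\tau(z)\notin\Q$. There are $H$, $r$ and an open immersion $d$ from a neighbourhood of $z$ in $Z$ to $\D(H,r)$, such that
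\begin{enumerate}[(i)]
\item $d_1=1/\tau$, and $d_i(z)\notin\Q$ for all $i$;
\item if $z$ is real and $\tau(z)>0$, then $H+\diag(d(z))$ is positive semidefinite.
\end{enumerate}
\end{prop}

We may \emph{rescale} the $i$th row and column by a positive integer $s_i$. This replaces $H_{ij}$ by $s_is_jH_{ij}$ and $d_i$ by $s_i^2d_i$. It preserves all the conclusions, except that $d_1$ becomes $s_1^2/\tau$.

\subsection{Proof of Theorem \ref{thm:main}}

We may assume that $Z$ is affine. If every function on $Z$ takes a rational value at $z$, replace $Z$ by $Z\times\Spec\Q(\sqrt2)$ and $z$ by a lift. Over $\R$ and over $\C$ this replaces $Z$ by two copies of itself, and we keep the one containing the lift. We can now choose $\tau$ with $\tau(z)$ irrational, and positive if $z$ is real.

Apply Proposition \ref{prop:matrix}, and rescale so that $H$ is integral. Let $N$ be obtained from $H$ by inserting distinct even integers on the diagonal, and put $x_i=d_i-N_{ii}$. If $z$ is not real, take the $N_{ii}$ so large that $N$ is positive definite.

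If $z$ is real, each $d_i(z)$ is positive and irrational. By Weyl's equidistribution theorem, the numbers $s^2d_i(z)$ for $s\ge1$ are equidistributed modulo $2$. After a further rescaling, we can therefore choose the $N_{ii}$ so that $-1<x_i(z)<0$. Then $N=G(x(z))-\diag(x(z))$ is again positive definite.

In both cases, $x$ is an open immersion from a neighbourhood of $z$ into $\M(N,r)$, and $x(z)$ is irrational. Let $Z^\circ\subset Z_\C$ be an affine neighbourhood of $z$ on which $x$ is defined and whose irreducible components all contain $z$. Let $\V=V_x$ over $\OO(Z^\circ)$, and let $Z^*$ be the set of points at which $x$ is irrational. Its complement is the union of the closed sets $\{x_i=q\}$ for $q\in\Q$. These are nowhere dense because they omit $z$.

Part (i) now follows from Propositions \ref{prop:basic}, \ref{prop:simple} and \ref{prop:fg}, and part (ii) from Theorem \ref{thm:def}. Part (iii) follows from Proposition \ref{prop:unitary}, whose hypotheses are open conditions on $\M(\R)$ since the rank is constant. \hfill$\Box$

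\subsection{Proof of Proposition \ref{prop:matrix}}

\subsubsection{Reduction to diagonal quadrics}

By adding variables, embed $Z$ in some $\A^m$ so that $\tau$ is a coordinate and $Z$ is cut out by equations of degree at most two. The rational linear forms $\ell$ with $\ell(z)\in\Q$ make up a proper subspace, whose complement is Zariski dense. We can therefore find $\ell_1,\dots,\ell_M$ in this complement whose squares span all quadratic forms. They also span all linear forms.

Put $q_a=\ell_a+K$, with $K\in\Q$ so large that all $q_a(z)>0$ if $z$ is real. The $q_a$ embed $\A^m$ as an affine subspace of $\A^M$, and every polynomial of degree at most two on $\A^m$ is a linear combination of $1$, the $q_a$ and the $q_a^2$. Hence $Z\subset\A^M$ is cut out by such combinations, and $\tau$ is an affine function of the $q_a$.

\subsubsection{Linear equations for an inverse matrix}

Let $Q_0$ be block diagonal, with one block $(d_1)$ and $M$ further blocks
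\[
\begin{pmatrix}d'_a&-1\\-1&d''_a\end{pmatrix},\qquad\text{whose inverses we write as}\qquad P_a=\begin{pmatrix}p_a&q_a\\q_a&p'_a\end{pmatrix}.
\]
Thus $q_a=(d'_ad''_a-1)^{-1}$, $p_a=d''_aq_a$ and $p'_a=d'_aq_a$. Put $u=1/d_1$. The scheme of invertible matrices $Q_0$ is then
\[ Y=\{\,p_ap'_a=q_a^2+q_a \text{ for all } a,\ \ u\text{ and all } q_a\text{ invertible}\,\}. \]
The open subscheme of $Z$ on which $\tau$ and the $q_a$ are invertible is cut out of $Y$ by affine linear equations. These are $u=\tau$, the equations $p'_a=1$, and the equations of $Z$ with $q_a^2$ replaced by $p_a-q_a$.

Add the first equation to each of the others. The $\nu$th equation then reads $u+\sum_a\phi_{\nu a}=\gamma_\nu$, where $\gamma_\nu\in\Q$ and $\phi_{\nu a}$ is a rational linear form either in $p_a,q_a$ or in $p'_a,q_a$. Such a form involves only one row of $P_a$, so it equals $v^TP_av'$ for some $v,v'\in\Q^2$. The equations can therefore be written as
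\begin{equation}\label{eq:bilinear}
c_{\nu,+}^T\,Q_0^{-1}\,c_{\nu,-}=\gamma_\nu
\end{equation}
with rational vectors $c_{\nu,\pm}$. Their first coordinates are $t_{\nu,\pm}=t_\nu^{\pm1}$, where each $t_\nu\in\Q^\times$ can be chosen freely.

\subsubsection{The matrix}

Let $I$ be the set of indices $(\nu,\pm)$, and put $m_{jl}=c_j^TQ_0^{-1}c_l$ for $j,l\in I$. Call an unordered pair $\{j,l\}$ \emph{free} if $j$ and $l$ belong to different equations. Enlarge $Q_0$ to a block diagonal matrix $Q$, of size $r$, by adding a $1\times1$ block $(d_{jl})$ for each free pair. Extend $c_j$ by the entry $1$ at the free pairs containing $j$, and by $0$ at the other free pairs. Let $C$ be the matrix with these columns.

Let $X$ be the symmetric $I\times I$ matrix with variable diagonal entries $d_j$, with the entry $\gamma_\nu$ at $\{(\nu,+),(\nu,-)\}$, and with a constant $K'\in\Q$ at every free pair. Define $H$ by
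\[ H+\diag(d)=\begin{pmatrix}Q&C\\C^T&X\end{pmatrix}. \]
Over any ring in which $Q$ is invertible, this matrix has rank $r$ if and only if $X=C^TQ^{-1}C$. The latter condition consists of the equations \eqref{eq:bilinear} together with
\[ 1/d_{jl}=K'-m_{jl},\qquad d_j=m_{jj}+\sum_{l:\ \{j,l\}\text{ free}}(K'-m_{jl}). \]
These last equations only determine the new variables. Hence the open subscheme of $\D(H,r)$ on which $Q$ is invertible is isomorphic to the open subscheme of $Z$ on which $\tau$, the $q_a$ and the $K'-m_{jl}$ for free pairs are invertible.

\subsubsection{Irrationality and positivity}

The functions $d_1=1/\tau$, $d'_a=1/q_a$ and $d''_a=q_a+1$ are irrational at $z$. Choose a $\Q$-linear map $\rho:\C\to\Q$ with $\rho(1)=0$ and $\rho(\tau(z))=1$. Up to additive constants independent of the $t_\nu$ and of $K'$, we have
\[ \rho(m_{jl}(z))=t_jt_l,\qquad \rho(d_j(z))=t_j^2-\sum_{l:\ \{j,l\}\text{ free}}t_jt_l. \]
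For free pairs $\{j,l\}$ and for $j\in I$, these are non-constant Laurent polynomials in the $t_\nu$. Choose the $t_\nu$ so that none of them vanishes. Then all $K'-m_{jl}(z)$ and $d_j(z)$ are irrational. In particular $z$ lies in the open subscheme above, and (i) holds.

If $z$ is real and $\tau(z)>0$, take $K'$ so large that all $K'-m_{jl}(z)$ are positive. The $a$th $2\times2$ block has first entry and determinant both equal to $1/q_a(z)>0$. So $Q$ is positive definite at $z$. Its Schur complement vanishes, which gives (ii). \hfill$\Box$

\section{Examples}\label{sec:ex}

\subsection{Obstructions and fields of moduli}

\begin{coro}
For every $m\ge2$ there is a simple unitary vertex operator algebra of finite type whose space of first order deformations is one dimensional, and whose non-trivial first order deformations extend modulo $\hbar^m$ but not modulo $\hbar^{m+1}$.
\end{coro}

\begin{proof}
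Apply Theorem \ref{thm:main} to $Z=\Spec\Q[t]/t^m$.
\end{proof}

\begin{coro}
Let $L\subset\C$ be a number field other than $\Q$. There is a rigid, simple vertex operator algebra $V$ of finite type, unitary if $L\subset\R$, whose conjugate by $\sigma\in\operatorname{Aut}(\C)$ is isomorphic to $V$ if and only if $\sigma$ fixes $L$ pointwise.
\end{coro}

\begin{proof}
The proof of Theorem \ref{thm:main}, applied to $Z=\Spec L$, gives $V=V_x$ with $\Q(x_1,\dots,x_n)=L$. The conjugate of $V_x$ is $V_{\sigma x}$, so Proposition \ref{prop:simple} applies.
\end{proof}

\begin{rmk}
Fixing the central charge does not improve the moduli spaces. Add a $1\times1$ block $(2)$ to $N$, and increase $r$ by one. This adds a free parameter $x_0$, which we take near an irrational number in $(-1,0)$. By \eqref{eq:c}, the condition that $c$ be constant can be solved uniquely for $x_0$. The deformations of the new algebra with constant central charge are thus again parameterized by $\Spf\widehat\OO_{Z_\C,z}$.
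\end{rmk}

\subsection{The icosahedral algebra}\label{ssec:ico}

Call a complex symmetric matrix $G$ \emph{rigid} if its off-diagonal entries are integers, its diagonal entries lie outside $\Q$, and no non-zero diagonal quadratic form vanishes on $\ker G$. Let $N$ be a positive definite even integral matrix with the same off-diagonal entries, so that $G=G(x)$. Then $V_x$ is simple and of finite type, and it is rigid by Corollary \ref{cor:tangent}. Block sums of rigid matrices are rigid, and the central charge \eqref{eq:c} is additive under block sums of pairs $(G,N)$.

Let $C$ be a symmetric conference matrix of order six. Thus $C$ has zero diagonal, entries $\pm1$ elsewhere, and $C^2=5I$. The matrix $C+\sqrt5\,I$ is the Gram matrix of six vectors along the diagonals of an icosahedron. Put
\[ G=5(C+\sqrt5\,I),\qquad N=5C+12I,\qquad x_i=5\sqrt5-12\in(-1,0). \]
Then $G$ is positive semidefinite of rank three, and $N$ is positive definite. The orthogonal projection onto $\ker G$ is $\Pi=\frac12(I-C/\sqrt5)$. If $\Pi\diag(\delta)\Pi=0$, the diagonal entries of this equation give $4\delta_i+\sum_j\delta_j=0$ for all $i$, so $\delta=0$. Hence $G$ is rigid. Proposition \ref{prop:unitary} and \eqref{eq:c} now give:

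\begin{prop}
There is a rigid, simple, unitary vertex operator algebra of finite type with central charge
\[ c=-3+\frac{18}{5\sqrt5-11}=\frac{93+45\sqrt5}2. \]
It is generated by three currents and twelve fields of weight seven.
\end{prop}

The block sum of $(G,N)$ with its Galois conjugate has central charge $93$.

\subsection{Proof of Theorem \ref{thm:c}}

Let $V$ be rigid and self-dual, and suppose that its central charge $c$ is transcendental. Choose a derivation $\delta$ of $\C$ with $\delta c=1$. Extending scalars along $a\mapsto a+\hbar\,\delta a$ gives a first order deformation of $V$ with central charge $c+\hbar$. This deformation is trivial, so $V[\hbar]/\hbar^2$ has a conformal vector $\omega+\hbar\eta$ of central charge $c+\hbar$ that induces the given grading. Thus $\eta_{(1)}=0$, and skew-symmetry gives
\[ 0=\eta_{(1)}\omega=2\eta-L_{-1}L_1\eta. \]
Therefore $L_2\eta=\frac32L_1L_1\eta$, which vanishes because $L_1V_1=0$. It follows that
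\[ (\omega+\hbar\eta)_{(3)}(\omega+\hbar\eta)=\tfrac c2\one+2\hbar L_2\eta=\tfrac c2\one, \]
a contradiction.

For the converse, let $\mathcal T\subset\C$ be the set of traces of rigid matrices with even off-diagonal entries. It is a group, since such matrices are closed under block sums and negation. Let $\vartheta\notin\Q$ be algebraic, and apply Proposition \ref{prop:matrix} with $Z=\Spec\Q(\vartheta)$ and $\tau=1/\vartheta$. The resulting point of $\D(H,r)$ is isolated and reduced. After rescaling all rows and columns except the first, we obtain a rigid matrix with even off-diagonal entries and first diagonal entry $\vartheta$. Rescaling the first row and column by $2$ or by $3$ changes its trace by $3\vartheta$ or by $8\vartheta$. Hence $\vartheta\in\mathcal T$, and so $\mathcal T$ contains every algebraic number.

Now let $\gamma$ be algebraic. Choose a rigid matrix $G$ with even off-diagonal entries and trace $\gamma/3$, say of size $n$ and rank $r$. Write $G=B+\diag(u)$, where $B$ is a positive definite integral matrix with odd diagonal entries and with trace divisible by $31$. Since $B\equiv I$ modulo $2$, the integer $M=93\det B$ is odd, and $MB^{-1}$ is an integral matrix congruent to $I$ modulo $2$. Thus $N=MB^{-1}+I$ is even and positive definite. The matrix
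\[ G'=MB^{-1}+M\diag(u)^{-1}=MB^{-1}\,G\,\diag(u)^{-1} \]
has kernel $\diag(u)\ker G$, so it is rigid of rank $r$. Moreover $G'=N+\diag(x)$ with $1+x_i=M/u_i$. By \eqref{eq:c}, the block sum of $M$ copies of $(G',N)$ has central charge
\[ M(r-n)+3\sum_iu_i=\gamma-M(n-r)-3\tr B=\gamma-93t \]
for some positive integer $t$. Adding $t$ copies of the pair of central charge $93$ from Section \ref{ssec:ico} gives a rigid, simple vertex operator algebra of finite type with central charge $\gamma$. \hfill$\Box$

\end{document}
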